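\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frk}{\mathfrak k}
\newcommand{\frz}{\mathfrak z}
\newcommand{\kk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[The Duflo isomorphism for nilpotent homogeneous spaces]
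{The Duflo isomorphism for nilpotent homogeneous spaces and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, first we use a semidirect product to realize the invariant differential operators on a homogeneous line bundle of a nilpotent group as a centralizer in a Weyl algebra. Then we introduce Frobenius pairs, which match an operator with a polynomial by congruences modulo primes, and compare the centralizers of the two members of a pair. We deduce that, for every nilpotent Lie algebra of characteristic zero, every subalgebra and every character of the subalgebra, the center of the algebra of invariant differential operators is canonically isomorphic to the Poisson center of the algebra of invariant polynomials. This is Duflo's conjecture for nilpotent groups. As applications, we prove the polynomial conjecture of Corwin and Greenleaf and compute the eigenvalues on Penney distributions.
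\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves Duflo's conjecture on invariant differential operators for nilpotent Lie algebras, and with it the polynomial conjecture of Corwin and Greenleaf.

Duflo showed that the center of the enveloping algebra $U(\g)$ of a finite-dimensional Lie algebra is isomorphic to $S(\g)^\g$ \cite{Du1}. The nilpotent case goes back to Dixmier, see \cite{Dix}. In 1986 Duflo proposed a version for homogeneous spaces \cite{Du2}. Let $\h\subset\g$ be a subalgebra, let $\lambda$ be a character of $\h$, and put $\h_\lambda=\{h-\lambda(h)\mid h\in\h\}$. The conjecture predicts an isomorphism of algebras
\begin{equation}\label{eq:duflo}
Z\Big(\big(U(\g)/U(\g)\h_\lambda\big)^\h\Big)\ \cong\
Z\Big(\big(S(\g)/S(\g)\h_\lambda\big)^\h\Big),
\end{equation}
where $Z$ denotes the center on the left and the Poisson center on the right. In general the left side is twisted by half-densities, but the twist is trivial for nilpotent $\g$. See \cite{Kn} for reductive groups, \cite{Ry} for Riemannian homogeneous spaces, and \cite{Bat,CT} for the approach by deformation quantization.

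For a real nilpotent group $G$, the problem is closely related to the representation induced from a unitary character of a connected subgroup $H$. Corwin and Greenleaf proved that the invariant differential operators commute when this representation has finite multiplicities \cite{CG}. They conjectured the converse, which was established by Fujiwara, Lion, Magneron and Mehdi \cite{FLMM}. They also conjectured that, in the case of finite multiplicities, the algebra of invariant operators is isomorphic to the algebra of $H$-invariant polynomials on $\lambda+\h^\perp$. This is known as the polynomial conjecture. It was verified under additional hypotheses, for example in \cite{Be,CG2,Fu}. The closest results concern the parallel problem for the restriction of an irreducible representation to a subgroup. Baklouti, Fujiwara and Ludwig solved that problem for finite multiplicities \cite{BFL}, and the version for centers is treated in \cite{BF}. To the best of our knowledge, the polynomial conjecture for induced representations and the nilpotent case of \eqref{eq:duflo} have remained open.

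We prove \eqref{eq:duflo} for every nilpotent Lie algebra over a field of characteristic zero, with no condition on $\h$, on $\lambda$ or on the multiplicities (Theorem \ref{thm:main}). The isomorphism has a direct description. In a PBW basis, it sends $w$ to the unique polynomial $\sum c_\alpha x^\alpha$ such that
\[
w^p\equiv\sum c_\alpha^p\,x^{p\alpha}\pmod p\qquad\text{for all large primes }p.
\]
We make no claim about Lie algebras that are not nilpotent.

The proof combines two ideas. The first one has a parallel in the work of Jiang and Sheng on relative Rota-Baxter Lie algebras \cite{JS}. They absorb a representation into a semidirect product, and then find the complex with coefficients in that representation inside the adjoint complex of the semidirect product. We apply a similar classical device in degree zero, where no Rota-Baxter operator is needed. Our coefficient module $U(\g)/U(\g)\h_\lambda$ has no multiplication. After passing to $\g\ltimes\kk[G/H]$, its invariants become adjoint invariants in a Weyl algebra, where one can use norms and common multiples. The second idea is due to Tsuchimoto \cite{Ts} and to Belov-Kanel and Kontsevich \cite{BK}: modulo $p$, the Poisson algebra of symbols reappears as the center of the Weyl algebra. It lets us compare denominators on the two sides of \eqref{eq:duflo}, so that the usual induction of Dixmier and Kirillov can be carried out without localizing.

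Here is the plan of the paper. In Section \ref{sec:semi}, we give the semidirect product realization. In Section \ref{sec:frob}, we introduce Frobenius pairs. In Section \ref{sec:cent}, we compare the centralizers of the two members of a Frobenius pair. In Section \ref{sec:main}, we prove the main theorem. Section \ref{sec:CG} contains the applications to monomial representations.

\section{Invariant differential operators and semidirect products}\label{sec:semi}

In this section, we recall the two algebras in \eqref{eq:duflo} and realize them as centralizers. Throughout, $\kk$ is a field of characteristic zero.

\begin{defi}
A {\bf nilpotent triple} $\tau=(\g,\h,\lambda)$ consists of a finite-dimensional nilpotent Lie algebra $\g$ over $\kk$, a subalgebra $\h$, and $\lambda\in\h^*$ with $\lambda([\h,\h])=0$. We put
\[
M_\tau=U(\g)/U(\g)\h_\lambda,\qquad A_\tau=S(\g)/S(\g)\h_\lambda,
\]
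and, for the adjoint action of $\h$,
\[
D_\tau=H^0(\h,M_\tau),\qquad P_\tau=H^0(\h,A_\tau).
\]
\end{defi}

Computing with representatives makes $D_\tau$ an associative algebra and $P_\tau$ a Poisson algebra. Complete a basis $h_1,\dots,h_m$ of $\h$ to a basis of $\g$ by $x_1,\dots,x_n$. By the PBW theorem, the monomials $x^\alpha=x_1^{\alpha_1}\cdots x_n^{\alpha_n}$ form a basis of $M_\tau$ and a basis of $A_\tau$. Both spaces are filtered by degree, with associated graded space $S(\g/\h)$. We write $\sigma(\cdot)\in S(\g/\h)$ for the principal symbol, with $\sigma(0)=0$. It is multiplicative on $D_\tau$. These facts hold over a field of any characteristic.

\begin{ex}\label{ex:semi}
Let $\frk$ be a subalgebra of a nilpotent Lie algebra $\g$. For the triple $\tau=(\frk\ltimes\g,\frk,0)$, we have $D_\tau=U(\g)^\frk$ and $P_\tau=S(\g)^\frk$.
\end{ex}

\begin{ex}
Let $\g$ have basis $x,y_1,y_2,z$ and nonzero brackets $[x,y_1]=y_2$, $[x,y_2]=z$. Take $\h=\kk y_1+\kk z$, $\lambda(y_1)=0$ and $\lambda(z)=1$. Then $D_\tau=\kk[y_2]$, while the image of $Z(U(\g))=\kk[z,y_2^2-2y_1z]$ is $\kk[y_2^2]$. Thus $Z(D_\tau)$ need not come from $Z(U(\g))$, even after localization.
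\end{ex}

For an affine space $X$ with coordinates $q_i$, let $\cW(X)=\kk\langle q_i,\partial_i\rangle$ be its Weyl algebra. Let $\cS(X)=\kk[q_i,\xi_i]$ be the Poisson algebra of symbols, with $\{\xi_i,q_j\}=\delta_{ij}$. A polynomial vector field is regarded as an element of either algebra. In a Poisson algebra, $\ad f$ means $\{f,\cdot\}$.

Let $H\subset G$ be the unipotent groups of $\h\subset\g$, and let $X=G/H$. We may choose the $x_i$ so that the spaces $\h+\kk x_1+\dots+\kk x_i$ form a chain of subalgebras, each an ideal in the next. Then
\[
(q,h)\longmapsto e^{q_nx_n}\cdots e^{q_1x_1}h
\]
identifies $X$ with $\mathbb A^n$ and the variety $G$ with $X\times H$. We use exponential coordinates on $H$, and write $\cW=\cW(X)$ and $\cS=\cS(X)$. The space $\kk[X]$ is a representation of $\g$, so we can form the semidirect product $\g\ltimes\kk[X]$.

\begin{pro}\label{pro:semi}
There are Lie algebra homomorphisms $\rho:\g\ltimes\kk[X]\to\cW$ and $\rho':\g\ltimes\kk[X]\to\cS$, equal to the identity on $\kk[X]$, with the following properties.
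\begin{enumerate}
\item[\rm(i)] $D_\tau$ is the centralizer of $\rho(\g)$ in $\cW$, and $P_\tau$ is the Poisson centralizer of $\rho'(\g)$ in $\cS$.
\item[\rm(ii)] Let $y\in\g$ commute with $\h$, and view it as an element of $D_\tau$ and of $P_\tau$. Each element of $\cW$ is killed by all sufficiently long products of the operators $\ad y$ and $\ad\rho(x)$, $x\in\g$. The same holds for $\cS$ and $\rho'$.
\end{enumerate}
\end{pro}

\begin{proof}
For $x\in\g$, define vector fields on $G$ by
\[
L_x\phi(g)=\tfrac{d}{dt}\big|_{0}\phi(ge^{tx}),\qquad
R_x\phi(g)=\tfrac{d}{dt}\big|_{0}\phi(e^{-tx}g).
\]
Then $L$ and $R$ are commuting representations of $\g$. Put $\cM=\cW(G)/\cW(G)L(\h_\lambda)$. The fields $L_x$ trivialize the tangent bundle of $G$. The fields $L_h$ with $h\in\h$ act only on the second factor of $X\times H$ and trivialize its tangent bundle. Therefore
\begin{equation}\label{eq:two}
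\cM=\kk[G]\otimes M_\tau=\cW\otimes\kk[H].
\end{equation}
The space $\cM$ carries commuting actions $\ad R(\g)$ and $\ad L(\h)$. In the first description, $\ad R(\g)$ acts only on $\kk[G]$, so its invariants are $M_\tau$. In the second one, $\ad L(\h)$ acts only on $\kk[H]$, so its invariants are $\cW$. Hence $D_\tau$ is the space of $\ad R(\g)$-invariants in $\cW$. The products of $D_\tau$ and $\cW$ agree, since both are computed on representatives in $\cW(G)$.

The class of $R_x$ in $\cM$ is $\ad L(\h)$-invariant. It is thus an element $\rho(x)\in\cW$, and $\ad R_x$ induces $\ad\rho(x)$ on $\cW$. This defines $\rho$ and proves (i) for $\cW$. In the same way, $\ad L_y$ induces $\ad y$. Now (ii) follows because the unipotent group $G\times G$ acts rationally on $\cW(G)$. The proof for $\cS$ is identical, with $\cA=\cS(G)/\cS(G)L(\h_\lambda)$ in place of $\cM$.
\end{proof}

\begin{rmk}
Let $V\subset\kk[X]$ be the finite-dimensional subrepresentation generated by $1,q_1,\dots,q_n$. Then $\g\ltimes V$ is nilpotent, and $\rho$ makes $\cW$ a primitive quotient of its enveloping algebra. So the semidirect product turns a problem on induced representations into a problem on restrictions. For real groups this connects it with the results of \cite{BF,BFL}. Our proof does not use those results.
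\end{rmk}

\section{Frobenius pairs}\label{sec:frob}

In this section, we introduce Frobenius pairs and show that they are compatible with the realization in Proposition \ref{pro:semi}.

A {\bf ring of definition} is a finitely generated subring $R\subset\kk$ that contains $1/(\dim\g)!$, the structure constants of $\g$, the numbers $\lambda(h_j)$, and the coordinates of the finitely many elements under discussion. A subscript denotes the ring of coefficients. For instance, $M_R=\bigoplus Rx^\alpha=U(\g_R)/U(\g_R)(\h_R)_\lambda$.

A {\bf reduction} of $R$ is a localization $\cO=R_{\mathfrak p}$ which is a discrete valuation ring whose maximal ideal is generated by a prime number $p$. We write $\kappa=\cO/p\cO$, and a bar denotes the image modulo $p$. Every $R$ has a reduction. Indeed, some $R[1/r]$ is smooth over $\mathbb Z$, and for large $p$ one can localize at a minimal prime over $p$.

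A statement holds {\bf for almost all reductions} if it holds for all reductions of all rings of definition containing some fixed one. By adjoining inverses, we can exclude finitely many $p$ and keep finitely many nonzero elements of $\kk$ nonzero in $\kappa$.

Let $p>\dim\g$ be a prime. All Lie monomials of length $p$ vanish in $\g$. By Jacobson's formula, $x\mapsto x^p$ is then an additive map from $\g_R$ to the center of $U(\g_R)/p$. So there is a ring homomorphism with central image
\[
\Phi:S(\g_R)/p\longrightarrow U(\g_R)/p,\qquad
\Phi(r)=r^p,\quad\Phi(x)=x^p\qquad(r\in R,\ x\in\g_R).
\]
Since $\Phi(h-\lambda(h))=(h-\lambda(h))^p$, it induces a ring homomorphism
\[
\Phi:A_R/p\longrightarrow(M_R/p)^{\h_R},\qquad
\Phi\Big(\sum c_\alpha x^\alpha\Big)=\sum c_\alpha^p\,x^{p\alpha}.
\]
For a Weyl algebra, we have the analogous ring homomorphism with central image
\[
\Phi:\cS_R/p\longrightarrow\cW_R/p,\qquad
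\Phi\Big(\sum c_{\alpha\beta}\,q^\alpha\xi^\beta\Big)=\sum c_{\alpha\beta}^p\,q^{p\alpha}\partial^{p\beta}.
\]
The corresponding maps over a residue field $\kappa$ are injective.

\begin{defi}
Elements $w\in D_\tau$ and $f\in P_\tau$ form a {\bf Frobenius pair}, written $w\sim f$, if there is a ring of definition $R$ such that
\[
w^p=\Phi(f)\quad\text{in }M_R/p
\]
for every prime $p$ that is not invertible in $R$. Frobenius pairs in $\cW\times\cS$ are defined in the same way.
\end{defi}

The condition persists when $R$ is enlarged. Hence it suffices to check it for large $p$, and it does not depend on the basis of $\g$. It is preserved by automorphisms of $\tau$ and by extensions of $\kk$.

\begin{ex}
In one variable, $\partial+q^2\sim\xi+q^2$ by Jacobson's formula. On the other hand, $(q\partial)^p\equiv q^p\partial^p+q\partial$ is not central modulo $p$, so $q\partial$ belongs to no Frobenius pair.
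\end{ex}

\begin{pro}\label{pro:basic}
Frobenius pairs of a nilpotent triple have the following properties.
\begin{enumerate}
\item[\rm(i)] We have $c\sim c$ for $c\in\kk$. If $w\sim f$, $w'\sim f'$ and $ww'=w'w$, then $w+w'\sim f+f'$ and $ww'\sim ff'$.
\item[\rm(ii)] If $w\sim f$, then $\sigma(w)=\sigma(f)$. In particular, $w=0$ if and only if $f=0$.
\end{enumerate}
\end{pro}

\begin{proof}
Modulo $p$, the $p$-th power is additive and multiplicative on commuting elements. This gives (i).

For (ii), take a reduction in which the nonzero coefficients of $w$, $f$ and $\sigma(w)-\sigma(f)$ stay nonzero. Taking symbols in $\bar w^p=\Phi(\bar f)$, we get $\sigma(\bar w)^p=\sigma(\bar f)^p$ in a polynomial ring over $\kappa$. Thus $\sigma(\bar w)=\sigma(\bar f)$, and so $\sigma(w)=\sigma(f)$.
\end{proof}

\begin{pro}\label{pro:compatible}
With the notations of Proposition \ref{pro:semi}, we have $\rho(x)\sim\rho'(x)$ for all $x\in\g$. Every Frobenius pair of $\tau$ is a Frobenius pair in $\cW\times\cS$.
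\end{pro}

\begin{proof}
Let $v=\sum v_i\partial_i$ be a locally nilpotent vector field on an affine space, with coefficients in $R$. Modulo $p$, the operator $v^p$ acts on polynomials as a derivation. For large $p$ it kills the coordinates, so it acts by zero. Hence $v^p-\sum v_i^p\partial_i^p$ acts by zero. This operator has order less than $p$ modulo $p$, and such operators act faithfully. Therefore $v^p=\Phi(v)$ modulo $p$ for large $p$. This applies to the fields $L_x$ and $R_x$ on $G$.

Enlarge $R$ so that the two trivializations used in \eqref{eq:two} are defined over $R$. Then \eqref{eq:two} holds over $R$. For large $p$, the map $\Phi$ of the affine space $G$ sends $L_h-\lambda(h)$ to $(L_h-\lambda(h))^p$, so it induces a map $\cA_R/p\to\cM_R/p$. On $A_R/p$ this is the map $\Phi$ of $\tau$, because $\Phi(L_x)=L_x^p$. On $\cS_R/p$ it is the map $\Phi$ of $X$. Thus the required congruences hold in $\cM_R/p$. They hold in $\cW_R/p$ since $\cW_R$ is a direct summand of $\cM_R$.
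\end{proof}

\section{Centralizers of Frobenius pairs}\label{sec:cent}

In this section, we show that one member of a locally nilpotent Frobenius pair centralizes $D_\tau$ exactly when the other one centralizes $P_\tau$. Inner derivations vanish on the image of $\Phi$, so we work with their exponentials.

Let $a$ be an element of $\cW$ or $\cS$ such that $\ad a$ is locally nilpotent. Its {\bf flow} is
\[
E_a=\exp(t\ad a)=\sum_{j\geq0}t^jE_a^{(j)},
\]
an automorphism of $\cW[t]$ or $\cS[t]$. It is determined by its values on finitely many generators. Hence it is defined over every large enough $R$, and so over $\cO$ and $\kappa$ for almost all reductions. Over all these rings,
\begin{equation}\label{eq:iter}
E_a^{(i)}E_a^{(j)}=\binom{i+j}{i}E_a^{(i+j)}.
\end{equation}
We extend $\Phi$ by $\Phi(t)=t^p$. The center of $\cW_\kappa$ is $\cZ=\kappa[q_i^p,\partial_i^p]$. The next proof uses the Poisson bracket on $\cZ$ as in \cite{BK}.

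\begin{lem}\label{lem:flow}
Let $w\sim f$ in $\cW\times\cS$, with $\ad w$ and $\ad f$ locally nilpotent. Then $E_w\circ\Phi=\Phi\circ E_f$ on $\cS_\kappa$ for almost all reductions.
\end{lem}

\begin{proof}
For $a,b\in\cZ$ with lifts $\tilde a,\tilde b\in\cW_\cO$, let $\langle a,b\rangle$ be the class of $p^{-1}[\tilde a,\tilde b]$ modulo $p$. It does not depend on the lifts, and it is a $\kappa$-linear derivation in each variable. Since $[\partial_i^p,q_i^p]\equiv p!\equiv-p\pmod{p^2}$, we have
\[
\langle\Phi(g),\Phi(g')\rangle=-\Phi(\{g,g'\}),\qquad\forall g,g'\in\cS_\kappa.
\]
For $b\in\cZ$, the element $[w,\tilde b]$ is divisible by $p$. Hence
\[
[w^p,\tilde b]=\sum_{j=1}^p\binom pj(\ad w)^j(\tilde b)\,w^{p-j}
\equiv(\ad w)^p(\tilde b)=p!\,E_w^{(p)}(\tilde b)\pmod{p^2}.
\]
Thus $E_w^{(p)}(b)=-\langle\Phi(\bar f),b\rangle$, which implies that
\begin{equation}\label{eq:generator}
E_w^{(p)}(\Phi(g))=\Phi(\{\bar f,g\}),\qquad\forall g\in\cS_\kappa.
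\end{equation}

The operator $E_w^{(1)}$ vanishes on $\cZ$. By \eqref{eq:iter}, so does $E_w^{(j)}$ whenever $p\nmid j$. Also by \eqref{eq:iter}, we have $E_w^{(pj)}=(E_w^{(p)})^j/j!$ over $\kappa$ for $j<p$.

Let $d$ bound the degrees in $t$ of the images of the standard generators under $E_w$ and $E_f$, and assume $p>d$. If $g$ is $q_i$ or $\xi_i$, then $\Phi(g)$ is the $p$-th power of a generator of $\cW_\kappa$. So $E_w(\Phi(g))$ has degree at most $pd$, and \eqref{eq:generator} gives
\[
E_w(\Phi(g))=\sum_{j=0}^d\frac{t^{pj}}{j!}\,\Phi\big((\ad\bar f)^jg\big)=\Phi(E_f(g)).
\]
The two ring homomorphisms agree on $\kappa$ and on the generators, so they are equal.
\end{proof}

Fix a basis $e_1,\dots,e_r$ of $\g$ such that $e_1,\dots,e_i$ span an ideal for each $i$. Let $(\cB,C)$ stand for $(\cW,D_\tau)$ or $(\cS,P_\tau)$. Let $\delta_i$ be $\ad\rho(e_i)$ or $\ad\rho'(e_i)$ accordingly, and let $E_i$ be its flow. We call an element of $\cB_\kappa$ {\bf invariant} if it is fixed by $E_1,\dots,E_r$. By Proposition \ref{pro:compatible} and Lemma \ref{lem:flow}, for almost all reductions,
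\begin{equation}\label{eq:inv}
b\in\cS_\kappa\text{ is invariant}\iff\Phi(b)\in\cW_\kappa\text{ is invariant}.
\end{equation}
Denote by $\bar C$ the image of $C\cap\cB_\cO$ in $\cB_\kappa$. The following lemma says that every invariant is a fraction of invariants from characteristic zero. It is important that no bound on the degree is imposed.

\begin{lem}\label{lem:lift}
For almost all reductions, the following holds. For every invariant $b\in\cB_\kappa$, there is a nonzero $e\in\bar C$ such that $eb\in\bar C$.
\end{lem}

\begin{proof}
Put $\cB^0=\cB$ and $\cB^i=\ker\delta_1\cap\dots\cap\ker\delta_i$. Then $\cB^r=C$, and $\delta_i$ preserves $\cB^{i-1}$. Whenever $\cB^i\neq\cB^{i-1}$, choose $s_i\in\cB^{i-1}$ such that $u_i=\delta_is_i$ is nonzero and $\delta_iu_i=0$. Consider any reduction over which the $E_i$ and $s_i$ are defined and the $\bar u_i$ are nonzero. Put $B^i=\cB^i\cap\cB_\cO$, and let $\bar B^i$ be its image in the domain $\cB_\kappa$.

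Any two nonzero elements $c,u\in B^i$ have a nonzero common left multiple in $B^i[1/p]$. Otherwise they would generate a free algebra over the field $\cO[1/p]$, contrary to the polynomial growth of $\cB$. Multiplying by a power of $p$, we obtain
\begin{equation}\label{eq:ore}
ec=c'u,\qquad e,c'\in B^i,\qquad(\bar e,\bar c')\neq(0,0).
\end{equation}

\emph{Claim. If $c\in\bar B^{i-1}$ is fixed by $E_i$, then $e'c\in\bar B^i$ for some nonzero $e'\in\bar B^i$.}

We may assume $\cB^i\neq\cB^{i-1}$. Choose a lift $\tilde c\in B^{i-1}$, and use induction on the degree $j$ of $E_i(\tilde c)$ in $t$. If $j\leq0$, then $\tilde c\in B^i$. If $j>0$, the leading coefficient $c_j$ lies in $B^i$, and $\bar c_j=0$ because $c$ is fixed. Write $ec_j=c'u_i^j$ as in \eqref{eq:ore}. Reducing modulo $p$ gives $\bar c'=0$, hence $\bar e\neq0$. So $e\tilde c-c's_i^j$ is a lift of the fixed element $\bar ec$. Since $E_i(s_i)=s_i+tu_i$, the image of this lift under $E_i$ has degree less than $j$. This proves the claim.

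Now we show by induction on $i$ that $eb\in\bar B^i$ for some nonzero $e\in\bar B^i$. This is clear for $i=0$. Suppose that $e\neq0$ and $eb$ lie in $\bar B^{i-1}$, and let $a_0$ be the leading coefficient of $E_i(e)$. Since $E_i(eb)=E_i(e)b$, both $a_0$ and $a_0b$ lie in $\bar B^{i-1}$. By \eqref{eq:iter}, $a_0$ is fixed by $E_i$. The claim gives a nonzero $a_1\in\bar B^i$ with $a_1a_0\in\bar B^i$. Applied to $a_1a_0b$, it gives a nonzero $a_2\in\bar B^i$ with $a_2a_1a_0b\in\bar B^i$. The element $a_2a_1a_0$ completes the induction.
\end{proof}

\begin{thm}\label{thm:transfer}
Let $w\sim f$ in $\cW\times\cS$, with $\ad w$ and $\ad f$ locally nilpotent. Then
\[
[w,D_\tau]=0\iff\{f,P_\tau\}=0.
\]
\end{thm}

\begin{proof}
We only use reductions for which Lemma \ref{lem:flow}, Lemma \ref{lem:lift} and \eqref{eq:inv} hold.

Assume $[w,D_\tau]=0$, and let $g\in P_\tau$. Take a reduction over which $g$ is defined and the nonzero coefficients of $\{f,g\}$ stay nonzero. By \eqref{eq:inv}, $\Phi(\bar g)$ is invariant. Thus $e\Phi(\bar g)\in\bar D_\tau$ for some nonzero $e\in\bar D_\tau$. The flow $E_w$ fixes $\bar D_\tau$ pointwise, and $\cW_\kappa[t]$ is a domain. So $E_w$ fixes $\Phi(\bar g)$. By Lemma \ref{lem:flow}, $E_f$ fixes $\bar g$. Hence $\{\bar f,\bar g\}=0$, and so $\{f,g\}=0$.

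Conversely, assume $\{f,P_\tau\}=0$, and suppose that $[w,a]\neq0$ for some $a\in D_\tau$. Then $E_w(a)$ has degree $j\geq1$ in $t$. Take a reduction over which $a$ is defined and the leading coefficient $u$ of $E_w(a)$ stays nonzero. The algebra $\cW_\kappa[t]$ is free of rank $p^{2n}$ over its center $\cZ[t]$. Let $N(\cdot)$ be the determinant of left multiplication. It commutes with automorphisms, and it does not vanish on nonzero elements because $\cW_\kappa[t]$ is a domain.

It follows that $N(\bar a)\in\cZ$ is invariant. The $p$-th power of any element of $\cZ$ is in the image of $\Phi$, so $N(\bar a)^p=\Phi(b)$ with $b\in\cS_\kappa$. By \eqref{eq:inv}, $b$ is invariant. Since $E_f$ fixes $\bar P_\tau$ pointwise, Lemma \ref{lem:lift} shows that $E_f$ fixes $b$. By Lemma \ref{lem:flow},
\[
N(E_w(\bar a))^p=E_w(\Phi(b))=\Phi(b)
\]
does not depend on $t$. But the coefficient of $t^{jp^{2n}}$ in $N(E_w(\bar a))$ is $N(\bar u)\neq0$. This is a contradiction.
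\end{proof}

\section{The Duflo isomorphism for nilpotent triples}\label{sec:main}

In this section, we prove the main theorem and compare it with the classical isomorphism.

\begin{thm}\label{thm:main}
Let $\tau$ be a nilpotent triple over a field of characteristic zero.
\begin{enumerate}
\item[\rm(i)] For each $w\in Z(D_\tau)$, there is a unique $\gamma_\tau(w)\in P_\tau$ such that $w\sim\gamma_\tau(w)$. This defines an isomorphism of $\kk$-algebras
\[
\gamma_\tau:Z(D_\tau)\longrightarrow Z(P_\tau).
\]
It preserves degrees and principal symbols, and it commutes with the automorphisms of $\tau$.
\item[\rm(ii)] $D_\tau$ is commutative if and only if $P_\tau$ is Poisson commutative.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{pro:basic}, (i) follows from the assertion that every element of either center is paired with some element of the other center. Indeed, $w\sim f$ and $w\sim f'$ imply $0\sim f-f'$, hence $f=f'$. Injectivity follows in the same way.

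We prove this assertion together with (ii), for all fields at once, by induction on $\dim\g+\dim\g/\h$. If $\h=\g$, both algebras equal $\kk$. So assume $\h\neq\g$, and let $\frz$ be the center of $\g$.

\medskip\noindent
{\bf Case 1: there is $z\in\frz\setminus\h$.}
Take $x_n=z$. Then $M_\tau$ and $A_\tau$ are free $\kk[z]$-modules on the monomials in $x_1,\dots,x_{n-1}$. For $\zeta$ in an extension field of $\kk$, let $\tau(\zeta)$ be the triple over $\kk(\zeta)$ obtained by adding $z$ to $\h$ and putting $\lambda(z)=\zeta$. Substituting $\zeta$ for $z$ gives algebra homomorphisms
\[
D_\tau\longrightarrow D_{\tau(\zeta)},\qquad P_\tau\longrightarrow P_{\tau(\zeta)}.
\]
This substitution commutes with $\Phi$, so it preserves Frobenius pairs.

Let $\tau'=\tau(\zeta)$ with $\zeta$ transcendental, and identify $K=\kk(\zeta)$ with $\kk(z)$. Then $M_{\tau'}=K\otimes_{\kk[z]}M_\tau$ and $D_{\tau'}=K\otimes_{\kk[z]}D_\tau$, and similarly on the Poisson side. Hence
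\begin{equation}\label{eq:centers}
Z(D_\tau)=Z(D_{\tau'})\cap M_\tau,\qquad Z(P_\tau)=Z(P_{\tau'})\cap A_\tau.
\end{equation}
The induction hypothesis applies to $\tau'$, and (ii) follows.

If $w\in D_\tau$ and $f\in P_\tau$ are paired for $\tau'$, then they are paired for $\tau$. Indeed, a ring of definition in $K$ is contained in some $R[z,1/g]$, with $R\subset\kk$ finitely generated and $g\in R[z]$ monic. Multiplication by $g$ is injective on $M_R/p$.

By \eqref{eq:centers}, it remains to show that $w\in M_\tau$ if and only if $f\in A_\tau$, for any nonzero pair $w\sim f$ of $\tau'$. Choose $c\in K^\times$ so that the coordinates of $cw$ and $cf$, taken together, are polynomials in $z$ without a common zero. Then $cw\sim cf$ for $\tau'$, hence for $\tau$, and hence for $\tau(\zeta)$ with any $\zeta$ algebraic over $\kk$. By Proposition \ref{pro:basic} (ii), $cw$ vanishes at $\zeta$ if and only if $cf$ does. So neither of them vanishes at any $\zeta$. Therefore
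\[
w\in M_\tau\iff c^{-1}\in\kk[z]\iff f\in A_\tau.
\]

\medskip\noindent
{\bf Case 2: $\frz\subset\h$ and $\frz\cap\ker\lambda\neq0$.}
Dividing by the ideal $\frz\cap\ker\lambda$ does not change $D_\tau$, $P_\tau$ or $\Phi$. The induction hypothesis applies to the quotient.

\medskip
In the remaining cases, $\frz=\kk z\subset\h$ and $\lambda(z)=1$. Since $\g\neq\frz$ is nilpotent, there is $y\in\g$ with $[\g,y]=\kk z$. The centralizer $\g_0$ of $y$ is an ideal of codimension one.

\medskip\noindent
{\bf Case 3: $\h\not\subset\g_0$.}
Choose $x\in\h$ with $[x,y]=z$, and put $\tau_0=(\g_0,\h\cap\g_0,\lambda|_{\h\cap\g_0})$. The natural maps $M_{\tau_0}\to M_\tau$ and $A_{\tau_0}\to A_\tau$ are bijective. They identify $D_\tau$ and $P_\tau$ with the kernels of the locally nilpotent derivation $\ad x$ on $D_{\tau_0}$ and $P_{\tau_0}$. The element $y$ is central in these two algebras, and $(\ad x)(y)=1$. By induction on the order of nilpotency, we get
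\[
D_{\tau_0}=D_\tau[y],\qquad P_{\tau_0}=P_\tau[y].
\]
This gives (ii). It also shows that $Z(D_\tau)$ and $Z(P_\tau)$ are the fixed points of $\exp(\ad x)$ in $Z(D_{\tau_0})$ and $Z(P_{\tau_0})$. Since $\exp(\ad x)$ is an automorphism of $\tau_0$, these fixed points correspond under $\gamma_{\tau_0}$.

\medskip\noindent
{\bf Case 4: $\h\subset\g_0$.}
Choose $x\in\g$ with $[x,y]=z$, and put $\tau_0=(\g_0,\h,\lambda)$. The element $y$ defines elements of $D_\tau$ and $P_\tau$. On
\[
M_\tau=\bigoplus_{j\geq0}x^jM_{\tau_0},\qquad A_\tau=\bigoplus_{j\geq0}x^jA_{\tau_0},
\]
the operator $\ad y$ acts as $-\partial/\partial x$. Thus $D_{\tau_0}$ and $P_{\tau_0}$ are the centralizers of $y$ in $D_\tau$ and $P_\tau$. In particular,
\[
Z(D_\tau)\subset Z(D_{\tau_0}),\qquad Z(P_\tau)\subset Z(P_{\tau_0}).
\]

Let $w\in Z(D_{\tau_0})$ and $f=\gamma_{\tau_0}(w)$. Then $w\sim f$ for $\tau$. By Proposition \ref{pro:compatible}, the same holds in the algebras $\cW$ and $\cS$ attached to $\tau$.

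We check that $\ad w$ is locally nilpotent on $\cW$. Let $\Delta$ consist of $\ad y$ and the operators in $\ad\rho(\g)$. Their common kernel is $D_{\tau_0}$. The operator $\ad w$ commutes with $\Delta$ and vanishes on this kernel. By induction on $j$, an element killed by all products of $j$ members of $\Delta$ is killed by $(\ad w)^j$. So Proposition \ref{pro:semi} (ii) gives the local nilpotency. The same argument applies to $\ad f$.

By Theorem \ref{thm:transfer}, $w\in Z(D_\tau)$ if and only if $f\in Z(P_\tau)$. Hence $\gamma_{\tau_0}$ restricts to the required bijection. Taking $w=f=y$, we also see that $D_\tau=D_{\tau_0}$ if and only if $P_\tau=P_{\tau_0}$. Now $D_\tau$ is commutative exactly when it equals $D_{\tau_0}$ and $D_{\tau_0}$ is commutative, and likewise for $P_\tau$. This proves (ii) and completes the induction.
\end{proof}

\begin{rmk}
For real groups and unitary characters, part (ii) is a form of the commutativity criterion of \cite{CG,FLMM}. The comparison of $D_\tau$ with $D_{\tau_0}$ for an ideal of codimension one is also the main issue in \cite{FLMM}, where it is treated by other means.
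\end{rmk}

\begin{pro}
For $\tau=(\g,0,0)$, the inverse of $\gamma_\tau$ is the symmetrization map $S(\g)^\g\to Z(U(\g))$.
\end{pro}

\begin{proof}
Let $w$ be the symmetrization of $f\in S(\g)^\g$, and put $f'=\gamma_\tau(w)$. Let $\frb$ be a polarization at $\ell\in\g^*$. The quotient maps send $w\sim f'$ to a Frobenius pair of the triple $(\g,\frb,\ell|_\frb)$. The image of $w$ is the scalar $f(\ell)$ by Dixmier's theorem \cite[\S6.6]{Dix}. The image of $f'$ is $f'(\ell)$, since $\ell+\frb^\perp$ lies in one coadjoint orbit. By Proposition \ref{pro:basic}, $f(\ell)=f'(\ell)$ for all $\ell$.
\end{proof}

Applying Theorem \ref{thm:main} to the semidirect product in Example \ref{ex:semi}, we obtain the following result.

\begin{cor}
For every subalgebra $\frk$ of a nilpotent Lie algebra $\g$, the center of $U(\g)^\frk$ is isomorphic to the Poisson center of $S(\g)^\frk$.
\end{cor}

\section{The Corwin-Greenleaf polynomial conjecture}\label{sec:CG}

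In this section, first we deduce the polynomial conjecture. Then we show that $\gamma_\tau$ computes the eigenvalues of invariant differential operators.

Let $G$ be a connected and simply connected real nilpotent Lie group, $H$ a connected closed subgroup, and $\chi$ a unitary character of $H$. Let $\g$ and $\h$ be the complexified Lie algebras. Put $\lambda=d\chi$, $\tau=(\g,\h,\lambda)$ and
\[
\Gamma=\{\ell\in\sqrt{-1}\,\mathrm{Lie}(G)^*\mid\ell|_\h=\lambda\}.
\]
Denote by $C^\infty(G/H,\chi)$ the space of smooth functions on $G$ with $\psi(gh)=\psi(g)\chi(h)$. Through left invariant vector fields, $D_\tau$ is the algebra of $G$-invariant differential operators on this space \cite{CG}. Moreover, $P_\tau=\mathbb C[\Gamma]^H$.

\begin{thm}\label{thm:CG}
The center of $D_\tau$ is isomorphic to the Poisson center of $\mathbb C[\Gamma]^H$. If the representation $L^2(G/H,\chi)$ has finite multiplicities, then $\gamma_\tau$ is an isomorphism
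\[
D_\tau\cong\mathbb C[\Gamma]^H.
\]
\end{thm}

\begin{proof}
The first statement is Theorem \ref{thm:main} (i). If the multiplicities are finite, then $D_\tau$ is commutative by \cite{CG}. By Theorem \ref{thm:main} (ii), both algebras then equal their centers.
\end{proof}

Let $\ell\in\Gamma$, and let $B$ be a connected subgroup whose complexified Lie algebra $\frb$ satisfies $\ell([\frb,\frb])=0$. Let $\chi_\ell$ be the character of $B$ with differential $\ell|_\frb$. The orbit $Y=HB/B$ is closed in $G/B$, so we have a nonzero intertwining operator
\[
I_\ell:C_c^\infty(G/B,\chi_\ell)\to C^\infty(G/H,\chi),\qquad
I_\ell\phi(g)=\int_{H/(H\cap B)}\phi(gh)\chi(h)^{-1}\,dh.
\]
Put $a(\phi)=I_\ell\phi(1)$. When $\frb$ is a polarization, $a$ is the Penney distribution. For finite multiplicities and generic $\ell$, it is an eigenvector of $D_\tau$, see \cite{Fu}. A sharper form of the polynomial conjecture asks that the eigenvalues define the isomorphism. The next theorem shows that they do.

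\begin{thm}
Let $w\in Z(D_\tau)$ and $c\in\mathbb C$. If $wI_\ell=cI_\ell$, then $c=\gamma_\tau(w)(\ell)$.
\end{thm}

\begin{proof}
In this proof, $\cW$, $\cS$, $\rho$ and $\rho'$ are those of the triple $(\g,\frb,\ell|_\frb)$, in real coordinates on $G/B$. Put $d=\dim G/B$. Let $\nu:U(\g)\to\cW$ be the antihomomorphism extending $-\rho$, and let $\nu':S(\g)\to\cS$ be the homomorphism extending $-\rho'$. Then $(uI_\ell\phi)(1)=a(\nu(u)\phi)$ for $u\in U(\g)$.

Let $J$ be the ideal of $Y$, and consider the right module
\[
\cN=\cW/\big(J\cW+\nu(\h_\lambda)\cW\big),
\]
with generator $\mathbf 1$. It maps onto $a\cW\neq0$. The vector fields coming from $\h$ span the tangent bundle of $Y$. Hence, under Kashiwara's equivalence \cite[Theorem 1.6.1]{HTT}, $\cN$ corresponds to a nonzero $D$-module on $Y_{\mathbb C}$ that is cyclic over $\mathbb C[Y]$. This is a line bundle with a connection, so $\cN$ is simple and $\cN\cong a\cW$.

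Choose representatives $\tilde w\in U(\g)$ of $w$ and $\tilde f\in S(\g)$ of $\gamma_\tau(w)$. The hypothesis now reads $\mathbf 1\,\nu(\tilde w)=c\mathbf 1$. Define $\cN_R$ by the same presentation, with $R$ large enough that this equality holds in $\cN_R$. For almost all reductions, we have
\[
\tilde w^p-\Phi(\tilde f)\in U(\g_\kappa)(\h_\kappa)_\lambda,
\]
and $\nu\circ\Phi=\Phi\circ\nu'$ by Proposition \ref{pro:compatible}. Thus the central element $\Phi(\nu'(\tilde f)-c)$ kills $\mathbf 1$ in $\cN_\kappa$, and so do $\Phi(J)$ and $\Phi(\nu'(\h_\lambda))$. Hence $\cN_\kappa$ is a finite module over $\cZ/\Phi(\bar Q)\cZ$, where
\[
Q=\big(J,\ \nu'(\h_\lambda),\ \nu'(\tilde f)-c\big)\subset\cS.
\]

Passing to the complexified groups, we have $\operatorname{Spec}\cS=G\times_B(\ell+\frb^\perp)$, and $\nu'$ is the pullback along $(g,\xi)\mapsto g\cdot\xi$. So $J$ and $\nu'(\h_\lambda)$ cut out the variety
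\[
H\times_{H\cap B}\big(\ell+(\h+\frb)^\perp\big).
\]
It is irreducible of dimension $d$ and contains $(1,\ell)$.

Suppose that $\tilde f(\ell)\neq c$. Then $\cS/Q$ has dimension less than $d$, and the same holds for almost all reductions. So $\cN_\kappa$ has Gelfand-Kirillov dimension less than $d$. On the other hand, apply generic freeness to $\operatorname{gr}\cN_R$ for the Bernstein filtration. It shows that $\cN_\kappa$ and $\cN$ have the same Hilbert function for almost all reductions. This contradicts Bernstein's inequality, which says that a nonzero $\cW$-module has Gelfand-Kirillov dimension at least $d$.
\end{proof}

\end{document}
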